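# The dual Sudakov minoration holds for all log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized dual Sudakov minoration conjecture stated by Mendelson, Milman and Paouris. If $X$ is a symmetric log-concave random vector and $K$ is a symmetric convex body, then at most $2e^p$ translates of $8\,\mathbb E\|X\|_K\,K$ with centres in the $L_p$-centroid body can be pairwise disjoint. The proof lifts to a permutation-symmetric space, and rests on a sharp inequality of Cameron–Martin type for log-concave measures. We also show that small-ball probabilities determine the rate-distortion function of a log-concave measure. Finally, we prove Latała's primal Sudakov conjecture up to a factor $\log^2p$, and with no loss for convexly separated sets.

## 1. Introduction

Throughout, $\mu$ is a probability measure on $\mathbb R^n$ with a log-concave density $f$, and $X,Y$ are independent with law $\mu$. "Symmetric" means symmetric about the origin. For $p\ge1$ put
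$$
\|t\|_p=(\mathbb E|\langle t,X\rangle|^p)^{1/p},\qquad B_p=\{t:\|t\|_p\le1\},\qquad Z_p=B_p^\circ .
$$
Thus $Z_p$ is the $L_p$-centroid body of $\mu$. We write $\|\cdot\|_K$ for the norm with unit ball $K$.

The packing number $M(A,K)$ is the largest number of points $x_i\in A$ for which the sets $x_i+K$ are pairwise disjoint. The covering number $N(A,K)$ is the least number of translates of $K$ that cover $A$. If $K$ is symmetric and convex, a maximal packing gives a cover of $A$ by $M(A,K)$ translates of $2K$ with centres in $A$.

### 1.1 The conjectures and previous results

Latała [8] and, independently, Mendelson, Milman and Paouris [12] conjectured that Sudakov's inequality extends to log-concave measures. In the formulation of [12] there are two statements. There should be a universal $C$ such that, for all symmetric $\mu$, all symmetric convex bodies $K$ and all $p\ge1$,
$$
M\Big(K,\;C\,\mathbb E\sup_{t\in K}\langle t,X\rangle\cdot B_p\Big)\le e^{Cp},\tag{P}
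$$
$$
M\big(Z_p,\;C\,\mathbb E\|X\|_K\cdot K\big)\le e^{Cp}.\tag{D}
$$
For Gaussian $\mu$, (P) is Sudakov's minoration and (D) is the dual inequality of Pajor and Tomczak-Jaegermann; see [10, §3.3].

For general $\mu$, the best results on (D) that we know are those of [12]:

- (D) holds when $K$ is an ellipsoid, and when $p\ge n$.
- When $K$ is the cube, it holds with a factor $\log n$ in the exponent and a factor $\log\log n$ in the radius.
- For general $K$, a weaker, dimension-dependent estimate follows from a positive answer to the slicing problem.

Inequality (P) is known for product measures (Talagrand [17], Latała [6]). It is also known for densities depending only on an $\ell_r$-norm and for $p\ge 2n\log(e+n)$ (Latała [8]). A recent preprint of Bednorz, Martynek and Meller [3] treats unconditional measures. For general $\mu$, comparison of moments gives the minoration with a loss of a factor $p$. We know of no earlier dimension-free bound whose loss is smaller than a power of $p$.

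Zhang [18] recently proved the related conjecture on weak and strong moments. That work bounds moments of norms and does not address (P) or (D).

### 1.2 Results

Our main result settles (D).

**Theorem A.** *Let $\mu$ be symmetric and let $K$ be a symmetric convex set with $\mu(K)>0$. For all $p\ge1$ and $\lambda\ge1$,*
$$
M(Z_p,\,4\lambda K)\le \frac{e^{p/\lambda}}{\mu(K)} .
$$
*In particular, $M\big(Z_p,\;8\,\mathbb E\|X\|_K\,K\big)\le 2e^p$ for every symmetric convex body $K$.*

The order $p/\lambda$ of the exponent is optimal already for ellipsoids [12]. Theorem A follows from an inequality that needs no symmetry. Let
$$
\Lambda(t)=\log\mathbb Ee^{\langle t,X\rangle},\qquad \Lambda^*(z)=\sup_t\{\langle t,z\rangle-\Lambda(t)\}.
$$

**Theorem B.** *Let $A$ be a convex set with $\mu(A)>0$, and let $b=\mathbb E[X\mid X\in A]$. For every $z\in\mathbb R^n$,*
$$
\mu\Big(\frac{b+z}{2}+A-A\Big)\ge e^{-\Lambda^*(z)}\mu(A).\tag{1}
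$$
*In particular, if $\mu$ is symmetric and $K$ is symmetric and convex, then*
$$
\mu\big(\tfrac12z+2K\big)\ge e^{-\Lambda^*(z)}\mu(K).\tag{2}
$$

Inequality (2) replaces the Gaussian bound $\gamma(z+K)\ge e^{-|z|^2/2}\gamma(K)$. The next theorem says that the mass of a single ball determines how many balls are needed to cover a log-concave measure.

**Theorem C.** *Let $K$ be a symmetric convex body.*

1. *If $\mu(a+K)=m>0$ and $0<\delta<1$, then some convex set of measure at least $1-\delta$ is covered by at most $2/(\delta m)$ translates of $9K$.*

2. *Define the small-ball function and the rate-distortion function by*
$$
\varphi(r)=-\log\sup_a\mu(a+rK),\qquad R(r)=\inf\{I(X;U):\|X-U\|_K\le r\text{ a.s.}\},
$$
*where $I$ is mutual information. Then $\varphi(r)\le R(r)\le\varphi(r/9)+5\log2$ for all $r>0$.*

3. *If $\mu$ is symmetric, then $\mu(5K+8eZ_p)\ge1-2e^{-p}/\mu(K)$ for all $p\ge1$. For $p=\log(4/\mu(K))$,*
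$$
N(Z_p,K)\ge\frac1{2\mu(27K)},\qquad N(Z_p,8K)\le\frac4{\mu(K)^2}.
$$

Parts 2 and 3 extend to log-concave measures the Gaussian relations of Dereich, Fehringer, Matoussi and Scheutzow [4] and of Kuelbs and Li [5]. When $\mu(K)\ge1/2$, the first assertion of part 3 is a form of Zhang's theorem with worse constants, and we claim no novelty for that case.

For (P) we obtain the following. For a nonempty bounded $T\subset\mathbb R^n$ put
$$
w(T)=\mathbb E\sup_{s,t\in T}\langle t-s,X\rangle .
$$
For symmetric $\mu$ this equals $2\,\mathbb E\sup_{t\in T}\langle t,X\rangle$. Let $J(p)=\lceil\log_2(2p)\rceil$.

**Theorem D.** *Let $\mu$ be symmetric, let $T$ be nonempty and bounded, and let $p\ge1$.*

1. *There is $S\subset T$ with $|S|\le e^{3p}$ and $T\subset\operatorname{conv}S+17\,w(T)B_p$.*

2. *$N\big(T,\;18J(p)\,w(T)B_p\big)\le e^{12pJ(p)}$.*

3. *If $|T|\ge e^p$ and $\|t-s\|_p\ge a$ for all distinct $s,t\in T$, then*
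$$
\mathbb E\sup_{t\in T}\langle t,X\rangle\ge\frac{a}{936\,J(p)^2}.
$$

The proof of part 1 gives the conjectured minoration, with universal constants, for sequences in which each point is far from the convex hull of its predecessors. Part 3 falls short of (P) by the factor $J(p)^2$, which we have not been able to remove.

Part 1 also bears on the question of when weak domination of random vectors implies strong domination [7].

**Corollary E.** *Let $\mu$ be symmetric. Let $W$ be any random vector in $\mathbb R^n$ with $\mathbb E|\langle t,W\rangle|^p\le\mathbb E|\langle t,X\rangle|^p$ for all $t$ and all $p\ge1$. Then, for every norm,*
$$
\mathbb E\|W\|\le C\log(en)\,\mathbb E\|X\|,
$$
*where $C$ is universal.*

### 1.3 The method

Liu [11] studies suprema of processes by passing to $N$ independent copies and restricting to a level set of a permutation-invariant statistic, the empirical distribution of the index. Permutations act transitively on this level set. All balls of a given radius then have the same mass, and covering numbers become reciprocals of ball masses.

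The obstacle in (D) is a lack of homogeneity of the same kind. Talagrand's proof of the Gaussian case [10, §3.3] needs translates of a ball to have comparable mass, and a general log-concave measure has no Cameron–Martin formula.

Our argument resembles Liu's lifting, but acts on the measure. We take $N=2$ and use the sum $X+Y$ as the invariant statistic. Its level sets are affine, so conditioning preserves log-concavity. On each level set the transposition of $X$ and $Y$ acts as a central reflection. Anderson's symmetrization [1] then replaces the event that $Y$ lies in a fixed ball by the event that $Y$ lies in a ball around $X$, without loss of mass. Sums and differences of two copies were used in the Gaussian setting by Schechtman, Schlumprecht and Zinn [16].

## 2. Preliminaries

We use two standard facts about log-concavity.

**(F1)** (Prékopa [15].) If $h$ is integrable and log-concave, $E$ and $F$ are convex, and $0<\theta<1$, then
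$$
\int_{(1-\theta)E+\theta F}h\ge\Big(\int_Eh\Big)^{1-\theta}\Big(\int_Fh\Big)^{\theta}.
$$
Consequently $x\mapsto\mu(x+M)$ is log-concave for every convex set $M$. It is also continuous, being a convolution of an integrable function with a bounded one. If $\mu$ and $M$ are symmetric, this function is even, so $\mu(x+M)\le\mu(M)$.

**(F2)** ([9, Proposition 3.8]; see also [12, §2.2].) If $\mu$ is symmetric, then $\|t\|_q\le(q/p)\|t\|_p$ for $1\le p\le q$.

The next lemma is due to Latała and Wojtaszczyk [9], up to constants. We include a proof to obtain the constants we use. Put $\Omega_p=\{z:\Lambda^*(z)\le p\}$.

**Lemma 1.** *If $\mu$ is symmetric and $p\ge1$, then $Z_p\subset\Omega_p\subset4eZ_p$.*

*Proof.* Let $V=\langle t,X\rangle$. The function $h(u)=\exp\max\{u^{1/p},\,p-1\}$ is convex on $[0,\infty)$, because $\exp(u^{1/p})$ is increasing and convex where $u^{1/p}\ge p-1$. By Jensen's inequality and symmetry,
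$$
e^{\|t\|_p}\le h(\mathbb E|V|^p)\le\mathbb E\,h(|V|^p)\le e^{p-1}\mathbb Ee^{|V|}\le2e^{p-1}e^{\Lambda(t)}\le e^{p+\Lambda(t)}.
$$
For $z\in Z_p$ this gives $\langle t,z\rangle-\Lambda(t)\le\|t\|_p-\Lambda(t)\le p$. This proves the first inclusion.

Now let $\|t\|_p=1$ and $\theta=p/(2e)$. By (F2), $\mathbb E|V|^k\le1+(k/p)^k$ for all integers $k\ge1$. Since $k!\ge(k/e)^k$,
$$
\mathbb Ee^{\theta V}\le e^{\theta}+\sum_{k\ge1}2^{-k}\le e^p .
$$
For $z\in\Omega_p$ we get $\theta\langle t,z\rangle\le\Lambda^*(z)+\Lambda(\theta t)\le2p$, that is, $\langle t,z\rangle\le4e$. ∎

## 3. The lifting lemma

**Lemma 2.** *Let $A,A'\subset\mathbb R^n$ be convex, and let $\psi:\mathbb R^n\to[0,\infty)$ be measurable. Then*
$$
\mathbb E\big[\psi(X+Y)\,\mathbf 1\{X\in A',\ Y\in A\}\big]\le\mathbb E\big[\psi(X+Y)\,\mathbf 1\{X-Y\in(A-A)\cap(A'-A')\}\big].
$$

*Proof.* The pair $(X+Y,\,X-Y)$ has density $2^{-n}f_s(d)$ at $(s,d)$, where
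$$
f_s(d)=f\Big(\frac{s+d}2\Big)f\Big(\frac{s-d}2\Big).
$$
Fix $s$. The function $f_s$ is log-concave, and it is integrable because $f$ is bounded. It is even, since $d\mapsto-d$ exchanges the two factors.

On the level set $X+Y=s$, the event $\{X\in A',\,Y\in A\}$ says that $d$ lies in the convex set
$$
E_s=(2A'-s)\cap(s-2A).
$$
By (F1) and evenness,
$$
\int_{\frac12(E_s-E_s)}f_s\ \ge\ \Big(\int_{E_s}f_s\int_{-E_s}f_s\Big)^{1/2}=\int_{E_s}f_s .
$$
Moreover $\frac12(E_s-E_s)\subset(A-A)\cap(A'-A')$, and the latter set does not depend on $s$. Multiply by $2^{-n}\psi(s)$ and integrate over $s$. ∎

Except in Section 7, we use the lemma with $A'=\mathbb R^n$.

## 4. Proofs of Theorems A and B

**Proof of Theorem B.** Put $M=A-A$, $g(x)=\mu(x+M)$ and $F=-\log g$. By (F1), $F:\mathbb R^n\to[0,\infty]$ is convex and lower semicontinuous. It is finite on $A$. Hence $F=F^{**}$, where $*$ denotes the Legendre transform.

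Fix $t\in\mathbb R^n$. In the following chain all terms may equal $+\infty$:
$$
\begin{aligned}
\mu(A)\,e^{\langle t,b\rangle+\Lambda(t)}
&\le\mathbb E\big[e^{\langle t,X+Y\rangle}\mathbf 1\{Y\in A\}\big]\\
&\le\mathbb E\big[e^{\langle t,X+Y\rangle}\mathbf 1\{X-Y\in M\}\big]\\
&\le\mathbb E\big[e^{2\langle t,X\rangle}\mathbf 1\{X-Y\in M\}\big]\\
&=\mathbb E\big[e^{2\langle t,X\rangle}g(X)\big]\ \le\ e^{F^*(2t)} .
\end{aligned}
$$
The first line uses independence and Jensen's inequality for the law of $Y$ given $Y\in A$. The second is Lemma 2. The third uses $e^{u+v}\le\frac12(e^{2u}+e^{2v})$ and the invariance of the event $\{X-Y\in M\}$ under exchanging $X$ and $Y$. In the last line we integrate out $Y$ and bound the integrand by its supremum.

Thus $F^*(2t)\ge\langle t,b\rangle+\Lambda(t)+\log\mu(A)$ for every $t$. Therefore
$$
F\Big(\frac{b+z}2\Big)=\sup_t\big\{\langle t,b+z\rangle-F^*(2t)\big\}\le\Lambda^*(z)-\log\mu(A),
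$$
which is (1). In the symmetric case $b=0$ and $K-K=2K$, which gives (2). If $\mu(K)=0$, (2) is trivial. ∎

**Sharpness.** Let $f(x)=e^{-x}$ on $[0,\infty)$, $A=[0,\varepsilon]$ and $z=2$. Then $\Lambda^*(2)=1-\log2$, and both sides of (1) are $(2/e+o(1))\,\varepsilon$ as $\varepsilon\to0$. So $A-A$ cannot be replaced in (1) by $c(A-A)$ for any $c<1$.

**Proof of Theorem A.** Let $z_1,\dots,z_N\in Z_p$ be such that the sets $z_i+4\lambda K$ are pairwise disjoint. Then the sets $z_i/(2\lambda)+2K$ are pairwise disjoint too.

The function $\Lambda^*$ is convex and vanishes at $0$, so Lemma 1 gives $\Lambda^*(z_i/\lambda)\le p/\lambda$. By (2),
$$
1\ge\sum_{i=1}^N\mu\Big(\frac{z_i}{2\lambda}+2K\Big)\ge Ne^{-p/\lambda}\mu(K).
$$
For the last assertion, apply this with $\lambda=1$ to the body $2\,\mathbb E\|X\|_K\,K$, which has measure at least $1/2$ by Markov's inequality. ∎

The same argument, with (1) in place of (2), gives $M(\Omega_p,4K)\le e^p/\sup_a\mu(a+K)$ without any symmetry assumption on $\mu$.

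## 5. Proof of Theorem C

**Part 1.** Let $g(x)=\mu(x+2K)$ and $\alpha=\delta m/2$. Put
$$
L=\{x:g(x)\ge\alpha\},\qquad E=2L-a+K .
$$
The set $L$ contains $a$, and both sets are convex by (F1).

If $X\notin E$ and $Y\in a+K$, then $X+Y\notin2L$. If $X+Y\notin 2L$, then $X\notin L$ or $Y\notin L$, by convexity. Lemma 2 with $\psi=\mathbf 1_{\mathbb R^n\setminus2L}$ therefore gives
$$
\begin{aligned}
m\,(1-\mu(E))&\le\mathbb P(X+Y\notin2L,\ Y\in a+K)\\
&\le\mathbb P(X+Y\notin2L,\ X-Y\in2K)\\
&\le2\,\mathbb P(X\notin L,\ X-Y\in2K)\\
&=2\,\mathbb E\big[g(X)\mathbf 1\{X\notin L\}\big]\le2\alpha .
\end{aligned}
$$
Hence $\mu(E)\ge1-\delta$.

Every set $x+2K$ with $x\in L$ has mass at least $\alpha$, so $M(L,2K)\le1/\alpha$. Thus $L$ is covered by at most $1/\alpha$ translates of $4K$, and $E$ by the same number of translates of $9K$.

**Part 2.** Suppose $\|X-U\|_K\le r$ almost surely. The conditional law of $X$ given $U$ is supported on $U+rK$. Its relative entropy with respect to $\mu$ is therefore at least $-\log\mu(U+rK)\ge\varphi(r)$. Averaging gives $I(X;U)\ge\varphi(r)$.

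For the upper bound, fix $a$ with $m=\mu(a+\frac r9K)>0$. By part 1, for each $j\ge1$ there is a set $E_j$ with $\mu(E_j)\ge1-2^{-j}$ that is covered by $N_j\le2^{j+1}/m$ translates of $rK$. Let $\tau$ be the least $j$ with $X\in E_j$. Then $\mathbb P(\tau>j)\le2^{-j}$, so $\mathbb E\tau\le2$.

Let $\iota$ be the index of the first translate in the cover of $E_\tau$ that contains $X$, and let $U$ be its centre. Give each pair $(j,i)$ with $i\le N_j$ the weight $2^{-j}/N_j$. These weights sum to one, so Gibbs' inequality bounds the Shannon entropy of $(\tau,\iota)$:
$$
I(X;U)\le H(\tau,\iota)\le\mathbb E\log(2^\tau N_\tau)\le(2\,\mathbb E\tau+1)\log2+\log\frac1m\le5\log2+\log\frac1m .
$$
Now optimize over $a$.

**Part 3.** We may assume $\delta:=2e^{-p}/\mu(K)<1$. Use the construction of part 1 with $a=0$, so that $\alpha=e^{-p}$.

For $x\in L$ let $y=\mathbb E[X\mid X\in x+2K]$, which lies in $x+2K$. Jensen's inequality gives $e^{\Lambda(t)}\ge\alpha e^{\langle t,y\rangle}$ for all $t$, so $y\in\Omega_p$. Hence $L\subset\Omega_p+2K$. By Lemma 1,
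$$
E\subset2\Omega_p+5K\subset8eZ_p+5K,
$$
which proves the first assertion.

For $p=\log(4/\mu(K))$, the set $8eZ_p+5K$ has measure at least $1/2$. It is covered by $N(Z_p,K)$ translates of $(8e+5)K\subset27K$, and each has measure at most $\mu(27K)$ by (F1). This gives the lower bound. The upper bound is $N(Z_p,8K)\le M(Z_p,4K)\le e^p/\mu(K)$, by Theorem A. ∎

## 6. The primal minoration

Part 1 of Theorem D combines Theorem A with the duality argument for convex separation of Artstein, Milman, Szarek and Tomczak-Jaegermann [2]. Part 2 then uses Maurey's sampling argument [14]. Passing from convex separation to ordinary covering at logarithmic cost is in the spirit of E. Milman's duality estimate [13].

**Proof of Theorem D.** Write $w=w(T)$. If $w=0$, then $T$ is a single point, so assume $w>0$. For $s,t\in T$ we have $\|t-s\|_1\le w$. By (F2),
$$
\|t-s\|_q\le qw\qquad(q\ge1).\tag{3}
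$$

*Part 1.* Consider the seminorm $|x|_T=\sup_{s,t\in T}\langle t-s,x\rangle$. The set $K=\{x:|x|_T\le2w\}$ has measure at least $1/2$. By Theorem A, $Z_p$ is covered by at most $2e^p$ translates of $8K$ with centres in $Z_p$. So there is $\mathcal N\subset Z_p$ with $|\mathcal N|\le2e^p$ such that every point of $Z_p$ is within $|\cdot|_T$-distance $16w$ of a point of $\mathcal N$.

Let $t_1,\dots,t_N\in T$ be a sequence in which each $t_j$, $j\ge2$, has $\|\cdot\|_p$-distance greater than $17w$ from $\operatorname{conv}\{t_1,\dots,t_{j-1}\}$. Since $Z_p$ is the dual unit ball, the separation theorem gives $z_j\in Z_p$ with
$$
\langle t_j-t_i,z_j\rangle>17w\qquad(i<j).
$$
Set $z_1=0$, and assign each index $j$ to a point $z\in\mathcal N$ with $|z_j-z|_T\le16w$.

If $i<j$ are assigned to the same $z$, then $\langle t_j-t_i,z\rangle>w$. By (3), the numbers $\langle t,z\rangle$, $t\in T$, lie in an interval of length $pw$. So at most $p+1$ indices are assigned to each $z$, and
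$$
N\le2(p+1)e^p\le e^{3p}.
$$
Take $S$ to be the set of points of such a sequence that cannot be extended.

*Part 2.* The norm $\|\cdot\|_2$ is Euclidean. We show by induction on $j\ge0$ that $T$ is covered by at most $e^{12pj}$ translates of
$$
Q_j=17jw\,B_p+r_jB_2,\qquad r_j=2^{1-j}w .
$$
The case $j=0$ is (3) with $q=2$.

Let $T'=T\cap(c+Q_j)$ be a nonempty piece of the $j$-th cover. Since $w(T')\le w$, part 1 gives $S\subset T'$ with $|S|\le e^{3p}$ and $T'\subset\operatorname{conv}S+17wB_p$. Write each $s\in S$ as $s=c+u_s+v_s$ with $u_s\in17jwB_p$ and $v_s\in r_jB_2$. Then
$$
T'\subset c+17(j+1)w\,B_p+\operatorname{conv}\{v_s:s\in S\}.
$$

Let $v\in\operatorname{conv}\{v_s\}$. Take four independent, identically distributed random elements $V_1,\dots,V_4$ of $\{v_s\}$ with mean $v$. Then
$$
\mathbb E\Big\|\frac{V_1+\dots+V_4}4-v\Big\|_2^2\le\frac{r_j^2}4=r_{j+1}^2 .
$$
So $v$ lies within Euclidean distance $r_{j+1}$ of one of at most $|S|^4\le e^{12p}$ averages. Hence $T'$ is covered by at most $e^{12p}$ translates of $Q_{j+1}$, which completes the induction.

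Take $j=J=J(p)$. By (F2) and monotonicity of moments, $B_2\subset pB_p$. Also $r_Jp\le w$. Thus $Q_J\subset(17J+1)wB_p\subset18JwB_p$.

*Part 3.* Let $J=J(p)$ and $q=p/(13J)$. If $q<1$, then (3) applied to two distinct points gives $a\le pw\le13Jw$.

If $q\ge1$, part 2 covers $T$ by at most $e^{12qJ}<e^p$ translates of $18JwB_q$. Two distinct points $s,t\in T$ lie in the same translate. By (F2),
$$
a\le\|t-s\|_p\le\frac pq\,\|t-s\|_q\le13J\cdot36Jw=468J^2w .
$$
In both cases the claim follows from $w=2\,\mathbb E\sup_{t\in T}\langle t,X\rangle$. ∎

**Proof of Corollary E.** Let $T$ be the dual unit ball of the norm, so that $w=w(T)=2\,\mathbb E\|X\|$. For every finite set $\mathcal U$ and $p\ge1$, the hypothesis gives
$$
\mathbb E\max_{u\in\mathcal U}|\langle u,W\rangle|\le|\mathcal U|^{1/p}\max_{u\in\mathcal U}\|u\|_p.\tag{4}
$$
Let $k=\lceil\log_2n\rceil$. For $0\le j\le k$, let $S_j$ be the set given by part 1 of Theorem D with $p=2^j$, and put $M_j=\max_{s\in S_j}\langle s,W\rangle$. By (4), $\mathbb EM_0\le e^3w$.

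Each $s\in S_{j+1}$ is a point of $\operatorname{conv}S_j$ plus a vector of $17wB_{2^j}$. Applying (4) with $p=2^j$ to these vectors gives
$$
\mathbb EM_{j+1}\le\mathbb EM_j+17e^6w .
$$

Finally,
$$
\|W\|\le M_k+17w\sup_{u\in B_{2^k}}\langle u,W\rangle .
$$
The ball $B_{2^k}$ contains a $\frac12$-net, in its own norm, of size at most $5^n$. The last supremum is at most twice the maximum of $|\langle u,W\rangle|$ over this net. By (4) and $2^k\ge n$, its expectation is at most $10$. Summing these bounds proves the corollary. ∎

## 7. A correlation inequality

The lifting lemma has one more immediate consequence. For Gaussian measures, the corresponding statement with $\sqrt2$ in place of $2$ appears in [16].

**Proposition F.** *If $\mu$ is symmetric and $K,L$ are symmetric convex sets, then*
$$
\mu\big(2(K\cap L)\big)\ge\mu(K)\,\mu(L).
$$
*No smaller dilation factor works for all $n$ and $\mu$.*

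*Proof.* By Lemma 2 with $\psi=1$, and then (F1),
$$
\mu(K)\mu(L)\le\mathbb P\big(X-Y\in2(K\cap L)\big)=\mathbb E\,\mu\big(X+2(K\cap L)\big)\le\mu\big(2(K\cap L)\big).
$$

For optimality, let $\mu$ be uniform on the unit ball of $\ell_1^{2m}$. Take $K=[-\varepsilon,\varepsilon]^m\times\mathbb R^m$ and $L=\mathbb R^m\times[-\varepsilon,\varepsilon]^m$. The unit ball of $\ell_1^k$ has volume $2^k/k!$, so as $\varepsilon\to0$,
$$
\frac{\mu(c(K\cap L))}{\mu(K)\mu(L)}\longrightarrow c^{2m}\binom{2m}{m}^{-1}.
$$
If $c<2$, this limit is less than $1$ for large $m$. ∎
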